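\documentclass[10pt]{amsart}
\usepackage{amssymb,enumitem}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\av}[1]{\left\langle#1\right\rangle}
\newcommand{\rms}[1]{[\![#1]\!]}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\title[Euler equations with transported variables]{Entropy solutions with large data for the Euler equations with transported variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the one-dimensional Euler equations with a pressure that depends on the density and on any number of variables carried by the flow. Such systems describe gases with variable potential temperature, two-fluid mixtures, and ideal plasmas in a transverse magnetic field. We prove that a global entropy solution exists whenever the data have finite relative energy and the transported variables have bounded variation. Neither quantity has to be small, and vacuum is allowed. The solution is a strong limit of solutions of the corresponding Navier--Stokes equations. We end by verifying the hypotheses for several models.
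\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The subject of this paper is the Cauchy problem for the $(n+2)\times(n+2)$ system
\begin{equation}\label{eq:system}
\begin{cases}
\rho_t+(\rho u)_x=0,\\
(\rho u)_t+\bigl(\rho u^2+p(\rho,w)\bigr)_x=0, & x\in\R,\ t>0,\\
(\rho w)_t+(\rho uw)_x=0,\\
(\rho,u,w)(x,0)=(\rho_0,u_0,w_0)(x), & x\in\R.
\end{cases}
\end{equation}
Here $\rho\ge0$ is the density, $u$ is the velocity, and $w$, with values in a compact convex set $K\subset\R^n$, collects the transported variables. The pressure $p$ is a given function whose local adiabatic exponent stays in a compact subset of $(1,3)$; the precise hypotheses are in Section~\ref{sec:math}. With $p=(\rho w)^\gamma$ we get the Euler equations with potential temperature and, for $\gamma=2$, the thermal shallow water equations. With $p=\rho^\gamma+\frac12(\rho w)^2$ we get isentropic ideal magnetohydrodynamics with transverse field $\rho w$. If $w$ is a mass fraction, \eqref{eq:system} describes two fluids moving with a common velocity.

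The eigenvalues of \eqref{eq:system} are $u\pm\sqrt{p_\rho}$, which are genuinely nonlinear, and $u$, which is linearly degenerate and has multiplicity $n$. They all coincide at the vacuum. Since shocks form in finite time, we work with weak solutions. Write $U=(\rho,\rho u,\rho w)$.

\begin{definition}
A measurable triple $(\rho,u,w)$ with $\rho\ge0$ and $w\in K$ is a weak solution of \eqref{eq:system} if
\begin{enumerate}[label=\textbf{D}.\arabic*]
\item $\rho$, $\rho u^2$ and $p$ are locally integrable on $\R\times[0,\infty)$;
\item for every $\varphi\in C_c^\infty(\R\times[0,\infty))$,
\begin{equation}\label{eq:weak}
\iint U\varphi_t+\bigl(uU+(0,p,0)\bigr)\varphi_x\,dxdt+\int U_0\,\varphi(x,0)\,dx=0 .
\end{equation}
\end{enumerate}
\end{definition}

Physical shocks dissipate the mechanical energy
\[
E=\tfrac12\rho u^2+\rho e(\rho,w),\qquad e(\rho,w)=\int_0^\rho\frac{p(s,w)}{s^2}\,ds .
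\]

\begin{definition}\label{def:entropy}
A weak solution is an entropy solution if
\begin{enumerate}[label=\textbf{D}.\arabic*,start=3]
\item $E$ and $u(E+p)$ are locally integrable on $\R\times[0,\infty)$;
\item for every non-negative $\varphi\in C_c^\infty(\R\times[0,\infty))$,
\begin{equation}\label{eq:entropy}
\iint E\varphi_t+u(E+p)\varphi_x\,dxdt+\int E_0\,\varphi(x,0)\,dx\ge0 .
\end{equation}
\end{enumerate}
\end{definition}

If $w$ is constant, \eqref{eq:system} is the $2\times2$ system of isentropic gas dynamics, and existence for large data is known by compensated compactness. Bounded solutions were constructed by DiPerna \cite{DiPerna}, Ding, Chen and Luo \cite{DCL}, Lions, Perthame and Tadmor \cite{LPT}, Lions, Perthame and Souganidis \cite{LPS}, and Chen and LeFloch \cite{CL}. Solutions of finite energy were obtained by LeFloch and Westdickenberg \cite{LW}, and, as limits of Navier--Stokes solutions, by Chen and Perepelitsa \cite{CP}. See \cite{CHLWW} for more general pressures.

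Much less is known when $w$ varies. Glimm's method \cite{Glimm} handles data of small variation away from the vacuum. Larger data were treated by Amadori and Corli \cite{AC} for a pressure linear in $\rho$, and by Holden, Risebro and Sande \cite{HRS} for $p=\rho^w$, in both cases under quantitative restrictions on the variation. Compensated compactness has been applied to special equations of state \cite{BBL,SLK}. The closest result for a polytropic gas is due to Frid, Holden and Karlsen \cite{FHK}. They add a fixed diffusion term to the equation for $w$, take $w_0$ smooth and periodic in the mass variable, and require that $\|(\rho_0,\rho_0u_0)\|_{L^\infty}$ lie below a threshold depending on $\gamma$. The obstacle is that sound waves are reflected and amplified where $w$ varies, so the invariant regions of the $2\times2$ system are lost. To our knowledge, global existence for \eqref{eq:system} with large data has been open, even for $p=(\rho w)^\gamma$ and smooth data.

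We solve this problem in Theorem~\ref{thm:main}: \emph{for all data of finite relative energy with $w_0$ of bounded variation, \eqref{eq:system} has a global entropy solution, obtained as a vanishing viscosity limit of the Navier--Stokes equations.}

Our strategy comes from the work of Koley and Risebro \cite{KR} on difference schemes for the Keyfitz--Kranzer system; see also Lu \cite{Lu}. They split the unknown into a ratio of conserved quantities, which is transported and therefore keeps its variation, and a remaining part, which is handled by compensated compactness. They also use Wagner's transformation \cite{Wagner}, under which the ratio becomes independent of time. For us the ratio is $w=(\rho w)/\rho$, and the remaining part is the pair $(\rho,u)$.

This pair has no uniform bound, and its entropy balances contain a term proportional to $w_x$, which is only a measure in the limit. We must therefore control the solution along individual particle paths. To do so we multiply an entropy of the type introduced in \cite{LPT} by the exponential of the accumulated variation of $w$. This is a nonlinear counterpart of the sidewise energy estimate for linear wave equations with $BV$ coefficients, see \cite{FZ}. It is the reason why no smallness is needed.

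The rest of the paper has five parts.
\begin{enumerate}
\item Section~\ref{sec:math} lists the assumptions and the compactness tools.
\item In Section~\ref{sec:pairs} we construct entropy pairs that depend on $w$, and reduce Young measures for a frozen value of $w$.
\item In Section~\ref{sec:visc} we introduce the viscous approximation and prove uniform estimates. The central one is Lemma~\ref{lem:side}.
\item In Section~\ref{sec:conv} we pass to the limit.
\item Section~\ref{sec:ex} contains the applications.
\end{enumerate}

\section{Mathematical Framework}\label{sec:math}
We impose the following conditions. The first two are required for $\rho>0$ and for $w$ in a neighborhood of $K$.
\begin{enumerate}[label=\textbf{A}.\arabic*]
\item\label{A1} $p$ is smooth, $p(0+,w)=0$, $p_\rho>0$, and for some $1<\gamma_-\le\gamma_+<3$,
\[
\gamma_--1\le \rho p_{\rho\rho}/p_\rho\le\gamma_+-1 .
\]
\item\label{A2} $|\nabla_wp_\rho|\le Cp_\rho$, and $|(\rho\partial_\rho)^jp|\le C_jp$ for every $j$.
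\item\label{A3} $\rho_0\ge0$ and $u_0$ are measurable, and $w_0:\R\to K$ has bounded variation.
\item\label{A4} There is a \emph{reference profile}, that is, a pair $\bar p(x),\bar u(x)$ of Lipschitz functions of bounded variation with $\inf\bar p>0$, such that the relative energy
\[
\CE=\tfrac12\rho(u-\bar u)^2+\rho e(\rho,w)-\rho\bar h+\bar p
\]
of the initial data is in $L^1(\R)$. Here $\bar h=e(\bar\rho,w)+\bar p/\bar\rho$, and $\bar\rho$ is defined by $p(\bar\rho,w)=\bar p$.
\end{enumerate}
For example, \ref{A4} holds for all data of bounded variation with $\inf\rho_0>0$: take for $\bar p$ and $\bar u$ mollifications of $p(\rho_0,w_0)$ and $u_0$. It is preserved by any change of finite energy on a bounded interval, including one that creates vacuum.

We write $X\lesssim Y$ if $X\le CY$, and $X\approx Y$ if also $Y\lesssim X$. Constants may depend on $p$, on the bounds for the data, on fixed test functions and on a time horizon. They never depend on the state or on the parameters $\delta$, $\eps$, $R$ below. Set
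\[
a=\rho\sqrt{p_\rho},\qquad z=\int_0^\rho\frac{\sqrt{p_\rho(s,w)}}{s}\,ds,\qquad r=|u|+z,\qquad \theta_\pm=\frac{\gamma_\pm-1}2 .
\]
For fixed $w$, each of $\rho$, $p$, $z$ can serve as independent variable, and $dp=a\,dz$. The quantity $\theta=\rho p_{\rho\rho}/(2p_\rho)\in[\theta_-,\theta_+]$ equals both $\partial_z\sqrt{p_\rho}$ and $\rho\partial_\rho\log\sqrt{p_\rho}$. Integrating, and using \ref{A2} to compare different values of $w$, we get
\begin{equation}\label{eq:sizes}
\begin{gathered}
\sqrt{p_\rho}\approx z,\qquad a\approx\rho z,\qquad p\approx\rho z^2,\qquad e\approx z^2,\\
(\rho/\rho')^{\theta_-}\lesssim \frac{z(\rho,w)}{z(\rho',w')}\lesssim(\rho/\rho')^{\theta_+}\quad\text{for }\rho'\le\rho .
\end{gathered}
\end{equation}
By \ref{A2}, $|\nabla_wp|\lesssim p$ at fixed $\rho$. Hence $|\nabla_w\rho|\lesssim\rho$ at fixed $p$, and
\begin{equation}\label{eq:aw}
|\nabla_wa|\lesssim a,\qquad|\nabla_wz|\lesssim z\qquad\text{at fixed }p .
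\end{equation}
With $\lambda=z/\sqrt{p_\rho}$ we have $z\partial_z=\lambda\rho\partial_\rho$ and $z\lambda_z=\lambda(1-\theta\lambda)$. So \ref{A2} also gives
\begin{equation}\label{eq:k}
k:=\frac{za_z}{2a}=\frac{\lambda(1+\theta)}2\approx1,\qquad|(z\partial_z)^jk|\le C_j .
\end{equation}
The last three terms of $\CE$ form the difference between the strictly convex, superlinear function $\rho\mapsto\rho e$ and its tangent at $\bar\rho$. Thus $\CE\ge0$, and there are $R_0\ge1$ and $c_0>0$ such that
\begin{equation}\label{eq:coercive}
\begin{gathered}
\rho+\rho r^2\lesssim1+\CE,\qquad\rho r^2\lesssim\CE\ \text{ if }r\ge R_0,\\
\rho\approx1\ \text{ and }\ r<R_0\ \text{ if }\CE\le c_0 .
\end{gathered}
\end{equation}

We shall use three standard results, stated on an open subset of $\R^2$.

\begin{lemma}[div-curl lemma, see \cite{Tartar}]\label{lem:div}
For $i=1,2$, let $(A_i^\eps,Q_i^\eps)\rightharpoonup(A_i,Q_i)$ in $L^2_\loc$, with $\partial_tA_i^\eps+\partial_xQ_i^\eps$ precompact in $H^{-1}_\loc$. Then $A_1^\eps Q_2^\eps-A_2^\eps Q_1^\eps\to A_1Q_2-A_2Q_1$ in distributions.
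\end{lemma}

\begin{lemma}[Murat's lemma, see \cite{Murat,Tartar}]\label{lem:murat}
Let a sequence be bounded in $W^{-1,\ell}_\loc$ for some $\ell>2$. If it is the sum of a sequence precompact in $H^{-1}_\loc$ and one bounded in $L^1_\loc$, then it is precompact in $H^{-1}_\loc$.
\end{lemma}

\begin{lemma}[Young measures, see \cite{Ball}]\label{lem:young}
Let $Y^\eps$ be bounded in $L^1_\loc$, with values in a closed subset $S$ of a Euclidean space. Along a subsequence there are probability measures $\nu_{x,t}$ on $S$ such that $\Psi(Y^\eps)\rightharpoonup\int\Psi\,d\nu_{x,t}$ in $L^1_\loc$ whenever $\Psi$ is continuous and $\Psi(Y^\eps)$ is locally equi-integrable. The subsequence converges locally in measure on the set where $\nu_{x,t}$ is a Dirac mass.
\end{lemma}

\section{Weak entropy pairs}\label{sec:pairs}
In this section we assume \ref{A1} and \ref{A2}. We regard entropies as functions of $(p,u,w)$, because $p$ and $u$ do not jump across contact discontinuities. In particular, their $w$-derivatives are always taken at fixed $(p,u)$. For frozen $w$, the functions $\rho\eta$ and $\rho u\eta+q$ form an entropy pair of the first two equations in \eqref{eq:system} if
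\begin{equation}\label{eq:pair}
q_p=\eta_u,\qquad a^2\eta_p=q_u .
\end{equation}
In the variables $(z,u)$ and $\eta^\pm=\eta\pm q/a$ this reads
\begin{equation}\label{eq:pm}
(\partial_z\mp\partial_u)\eta^\pm=\frac kz\,(\eta^\mp-\eta^\pm).
\end{equation}
We write $I=[u-z,u+z]$.

\begin{lemma}\label{lem:exist}
For each $\psi\in C^\infty(\R)$ there is a unique solution $(\eta[\psi],q[\psi])$ of \eqref{eq:pair}, smooth in $(p,u)$ for $p>0$, such that $\eta^\pm[\psi]\to\psi(u)$ locally uniformly as $p\to0$. The values $\eta^\pm[\psi]$ are the means of $\psi$ with respect to two probability measures on $I$. The solution and its $u$-derivatives are $C^1$ in $(p,u,w)$, and
\begin{equation}\label{eq:duhamel}
|\nabla_w\eta[\psi]|+\frac{|\nabla_wq[\psi]|}a\lesssim\int_0^z\max_{|u'-u|\le z-z'}\Bigl|\frac{q[\psi']}a(z',u')\Bigr|\,dz' .
\end{equation}
\end{lemma}

\begin{proof}
Since $k>0$, integration along characteristics shows that \eqref{eq:pm} preserves order, and constants are solutions. This gives a maximum principle. If sources are added to \eqref{eq:pm}, then $|\eta^\pm|$ at the apex of a characteristic triangle in $\{z>0\}$ is at most the maximum on the base plus the $z$-integral of the maximum of the sources.

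Solve the linear hyperbolic system \eqref{eq:pair} for $p\ge p_0>0$, with $(\eta,q)=(\psi,0)$ at $p=p_0$. The solution is smooth in all variables. The maximum principle, applied to its $u$-derivative, bounds $|\eta_u|$ and $|q_u|/a$ by $\max_I|\psi'|$. As $a$ increases with $z$, integration of \eqref{eq:pair} gives $|\eta^\pm-\psi(u)|\le2z\max_I|\psi'|$. By the maximum principle again, these solutions and their $u$-derivatives converge locally uniformly as $p_0\to0$, and the limit is unique. It depends linearly and monotonically on $\psi|_I$ and reproduces constants, which gives the probability measures.

The $w$-derivative of an approximate solution has zero data and solves \eqref{eq:pm} with the source $-2(\nabla_w\log a)\,q_u/a$ in both equations. By \eqref{eq:aw} this source is locally bounded up to $z=0$, and it converges as $p_0\to0$. So the $w$-derivatives converge locally uniformly, and \eqref{eq:duhamel} follows.
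\end{proof}

By uniqueness, the construction commutes with translation and differentiation in $u$. The reflection $u\mapsto-u$, $\psi\mapsto\psi(-\cdot)$ exchanges $\eta^+$ and $\eta^-$. Moreover
\begin{equation}\label{eq:qint}
q[\psi](z,u)=\int_0^za(z')\,\eta[\psi'](z',u)\,dz',
\end{equation}
and the functions $\psi(s)=1,\ s,\ s^2/2$ generate the pairs
\begin{equation}\label{eq:basic}
(1,0),\qquad(u,p),\qquad(u^2/2+e,\ pu).
\end{equation}

Next we estimate the pairs generated by a narrow bump. Fix $w$, $\delta>0$ and $\psi\in C_c^\infty(-1,1)$, and set
\begin{equation}\label{eq:PM}
(P,M)(z,u)=\Bigl(\frac{a(\delta z)}{a(\delta)}\Bigr)^{1/2}(\eta^+,\eta^-)[\psi(\cdot/\delta)](\delta z,\delta u).
\end{equation}
These functions vanish for $|u|\ge z+1$. With $\kappa(z)=k(\delta z)$ they satisfy
\begin{equation}\label{eq:PMeq}
z(\partial_z-\partial_u)P=\kappa M,\qquad z(\partial_z+\partial_u)M=\kappa P .
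\end{equation}
By reflection it is enough to study them for $u\le0$. Let $b=1+\sup k$, and fix an integer $N\ge2b+3$.

\begin{lemma}\label{lem:edge}
Let $z\ge1$, $-z-1\le u\le0$ and $d=u+z+2$. For every $j\ge0$,
\[
|\partial_u^jP|\lesssim d^{\,b-j},\qquad|\partial_u^jM|\lesssim\frac{d^{\,b+1-j}}z,\qquad\Bigl|\partial_u^{j+1}M-\frac\kappa{2z}\partial_u^jP\Bigr|\lesssim\frac{d^{\,b+1-j}}{z^2}.
\]
The constants depend on $\psi$ and $j$, but not on $\delta$ or $w$.
\end{lemma}

\begin{proof}
The field $Z=z\partial_z+u\partial_u$ commutes with $z(\partial_z\mp\partial_u)$. Therefore $P_i=Z^iP$ and $M_i=Z^iM$ satisfy
\begin{equation}\label{eq:Zi}
z(\partial_z-\partial_u)P_i=Z^i(\kappa M),\qquad z(\partial_z+\partial_u)M_i=Z^i(\kappa P).
\end{equation}
By \eqref{eq:k}, $Z^i(\kappa M)-\kappa M_i$ is a combination of $M_0,\dots,M_{i-1}$ with bounded coefficients depending only on $z$, and likewise for $P$. We prove the first two estimates for all $P_i$ and $M_i$, by induction on $j$.

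Let $j=0$. Fix $l$, and give the vectors $\mathbf P=(P_i)_{i\le l}$ and $\mathbf M=(M_i)_{i\le l}$ the norm $|\mathbf P|=\sum\mu^i|P_i|$. If $\mu>0$ is small, then
\[
|z(\partial_z-\partial_u)\mathbf P|\le b|\mathbf M|,\qquad|z(\partial_z+\partial_u)\mathbf M|\le b|\mathbf P| .
\]
At $z=1$ both vectors are bounded, by Lemma~\ref{lem:exist} and \eqref{eq:PMeq}. Gronwall's inequality gives $|\mathbf P|+|\mathbf M|\lesssim z^b$ for $z\ge1$ and all $u$. This is sufficient where $z\le2d$.

Now fix $D\ge1$, and let $\Pi(z)$ be the maximum of $|\mathbf P(z',u')|$ for $1\le z'\le z$ and $u'+z'+2\le D$. Start at a point with $z\ge2D$ and $d\le D$, and follow the line $u-z=\text{const}$ backwards. We leave the support before $z$ has decreased by $D/2$, so $|\mathbf M(z,u)|\le bD\,\Pi(z)/z$. Integration along the lines $u+z=\text{const}$ then gives
\[
\Pi(z)\le\Pi(2D)+\int_{2D}^z\frac{b^2D\,\Pi(z')}{z'^2}\,dz' .
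\]
Hence $\Pi(z)\lesssim\Pi(2D)\lesssim D^b$. The choice $D=d$ completes the case $j=0$.

For the induction step, write \eqref{eq:Zi} as
\[
(u+z)\partial_uP_i=P_{i+1}-Z^i(\kappa M),\qquad(u-z)\partial_uM_i=M_{i+1}-Z^i(\kappa P),
\]
and apply $\partial_u^j$. Since $d\le3z$, the induction hypothesis yields
\[
|(u+z)\partial_u^{j+1}P_i|+|(u-z)\partial_u^{j+1}M_i|\lesssim d^{\,b-j}.
\]
We have $|u-z|\ge z$, and $u+z\ge d/3$ if $d\ge3$. If $d<3$, we use instead the identity $\partial_u^{j+1}P_i=(Z+j+1)^i\partial_u^{j+1}P$ and the case $j=0$ for $\psi^{(j+1)}$. This closes the induction. The third estimate follows by applying $\partial_u^j$ to $2zM_u-\kappa P=(u+z)M_u-M_1$.
\end{proof}

\begin{lemma}\label{lem:kernel}
For fixed $w$ we have $\eta^\pm[\psi](z,u)=\int\chi^\pm(z,u-s)\psi(s)\,ds$. The kernels $\chi^\pm(z,u)$ are continuous for $z>0$, positive for $|u|<z$ and zero otherwise, and $\chi^\pm\lesssim1/z$.
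\end{lemma}

\begin{proof}
Choose $\phi\in C_c^\infty(-\frac12,\frac12)$ with integral one and vanishing moments of orders $1,\dots,N-1$, and let $\phi_\delta=\delta^{-1}\phi(\cdot/\delta)$. Then $\phi_1-\phi_2=\psi^{(N)}$ for some $\psi\in C_c^\infty(-1,1)$. For $\delta\le z$, Lemma~\ref{lem:edge} and \eqref{eq:sizes} give
\[
|\eta^\pm[\phi_\delta-\phi_{2\delta}]|\lesssim\frac1\delta\Bigl(\frac{a(\delta)}{a(z)}\Bigr)^{1/2}\lesssim\frac1z\Bigl(\frac\delta z\Bigr)^{(1/\theta_+-1)/2}.
\]
The exponent is positive because $\gamma_+<3$. Also $|\eta^\pm[\phi_\delta]|\lesssim1/z$ for $\delta\ge z$. So, along $\delta=2^{-j}$, the functions $\eta^\pm[\phi_\delta]$ converge locally uniformly to continuous limits $\chi^\pm\lesssim1/z$. These are the densities of the measures in Lemma~\ref{lem:exist}.

The functions $\sqrt a\,\chi^\pm\ge0$ satisfy \eqref{eq:PMeq}, with $\kappa=k$, along characteristics. Suppose that one of them vanishes at $(z_1,u_1)$. Then both vanish on its backward characteristic, and hence, by the other equation, in the whole backward triangle. If $|u_1|<z_1$, this triangle contains $\{z\}\times[-z,z]$ for small $z$. This contradicts $\int\chi^\pm\,du=1$.
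\end{proof}

Let $\rms g=\bigl(z^{-1}\int_Ig^2\,ds\bigr)^{1/2}$. At a point $(z',u')$ of the backward triangle of $(z,u)$, Lemma~\ref{lem:kernel} gives $|\eta^\pm[g]|\lesssim(z/z')^{1/2}\rms g$. Inserting this in \eqref{eq:duhamel}, either directly or through \eqref{eq:qint}, we obtain
\begin{equation}\label{eq:bounds}
|\eta[\psi]|+\frac{|q[\psi]|}a\lesssim\rms\psi,\qquad|\nabla_w\eta[\psi]|\lesssim z\rms{\psi'},\qquad|\nabla_wq[\psi]|\lesssim pz\rms{\psi''}.
\end{equation}

\subsection{Reduction of Young measures}
For $f\in C_c^\infty(\R)$ set $A_f=\rho\eta[f]$ and $Q_f=\rho u\eta[f]+q[f]$. These vanish unless $I$ meets the support of $f$, so
\begin{equation}\label{eq:AQ}
|A_f|+|Q_f|\lesssim\rho(1+z)\max|f|,
\end{equation}
with a constant that depends on $f$ only through its support. We extend them by zero to $\rho=0$. They are then continuous functions of $(\rho,m,w)\in[0,\infty)\times\R\times K$, where $m=\rho u$.

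For power laws the next result is in \cite{LW,CP}. Its extension in \cite{CHLWW} excludes pressures such as $\rho^{5/3}+\rho^2$, which we need, so we give a proof. The use of the three-term identity \eqref{eq:three} follows \cite{LPS}.

\begin{theorem}\label{thm:reduction}
Fix $w\in K$. Let $\nu$ be a probability measure on $\{(\rho,m):\rho\ge0\}$, and let $\av\cdot$ denote its mean. Assume that $\av{\rho^2(1+z)^2}<\infty$ and
\begin{equation}\label{eq:tartar}
\av{A_fQ_g-A_gQ_f}=\av{A_f}\av{Q_g}-\av{A_g}\av{Q_f}\quad\text{for all }f,g\in C_c^\infty(\R).
\end{equation}
Then $\nu$ is either concentrated on $\{\rho=0\}$ or a Dirac mass.
\end{theorem}

\begin{proof}
We have $A_fQ_g-A_gQ_f=\rho\Delta(f,g)$, where
\[
\Delta(f,g)=\eta[f]q[g]-\eta[g]q[f]=\tfrac a2\bigl(\eta^-[f]\eta^+[g]-\eta^+[f]\eta^-[g]\bigr).
\]
Take an even $\psi\in C_c^\infty(-1,1)$ with $\psi\ge0$ and $\psi=1$ on $[-\frac12,\frac12]$. For $s\in\R$ and $\delta>0$ define
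\[
f_j=\psi^{(j)}\Bigl(\frac{\cdot-s}\delta\Bigr),\qquad H_j(s)=\frac{\av{A_{f_j}}}\delta,\qquad\Delta_{i,j}=\frac{\Delta(f_i,f_j)}{a(\delta)\delta^2}.
\]
Expanding each term by \eqref{eq:tartar}, we see that
\begin{equation}\label{eq:three}
H_0\av{\rho\Delta_{N,N+1}}=H_N\av{\rho\Delta_{0,N+1}}-H_{N+1}\av{\rho\Delta_{0,N}} .
\end{equation}
We shall integrate this in $s$ and let $\delta\to0$.

Let $H(s)=\frac12\av{\rho(\chi^++\chi^-)(z,u-s)}$. By \eqref{eq:sizes}, $\rho/z\lesssim1+\rho$, so $\av{\rho/z}<\infty$. Lemma~\ref{lem:kernel} and dominated convergence show that $H$ is continuous and tends to zero at infinity. As $H_j(s)=\int H(s+\delta s')\psi^{(j)}(s')\,ds'$, we get
\begin{equation}\label{eq:Hlim}
H_0\to H\int\psi,\qquad H_N\to0,\qquad H_{N+1}\to0\qquad\text{uniformly in }s .
\end{equation}

With $(P,M)$ from \eqref{eq:PM},
\[
\Delta_{i,j}=\frac1{2\delta^2}\bigl(\partial_u^iM\,\partial_u^jP-\partial_u^iP\,\partial_u^jM\bigr)\Bigl(\frac z\delta,\frac{u-s}\delta\Bigr).
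\]
Let $i+j\ge N$. If $\delta\le z$, Lemma~\ref{lem:edge} gives
\begin{equation}\label{eq:conc}
|\Delta_{i,j}|\lesssim\frac1{z\delta}\Bigl(1+\frac{\operatorname{dist}(s,\{u-z,u+z\})}\delta\Bigr)^{-2}.
\end{equation}
If $\delta>z$, then $|\Delta_{i,j}|\lesssim\delta^{-2}\one_{|s-u|\le2\delta}$. In both cases
\begin{equation}\label{eq:dom}
\int|\Delta_{i,j}|\,ds\lesssim1/z .
\end{equation}

Next fix a state with $\rho>0$, and let $\zeta=z/\delta\ge1$. An integration by parts and the third estimate of Lemma~\ref{lem:edge} give
\begin{align*}
-\int_u^\infty\Delta_{N,N+1}\,ds&=\frac1\delta\int_{-\infty}^0\bigl(\partial_u^NP\,\partial_u^{N+1}M\bigr)(\zeta,u')\,du'-\frac1{2\delta}\bigl(\partial_u^NP\,\partial_u^NM\bigr)(\zeta,0)\\
&=\frac{k(z)}{2z}\int_{-\infty}^0|\partial_u^NP(\zeta,u')|^2\,du'+O(\delta/z^2).
\end{align*}
The last integral is bounded below. Indeed, $M\ge0$, so $P$ increases along its characteristics, and $P(\zeta,-\zeta)\ge P(\frac14,-\frac14)\ge4^{-b}$. Since $P(\zeta,u')=0$ for $u'\le-\zeta-1$, Taylor's formula gives $\int_{-\zeta-1}^{-\zeta}|\partial_u^NP|\,du'\ge4^{-b}$. The function $\Delta_{N,N+1}$ is even in $s-u$, so the half-line $s<u$ contributes the same amount. With \eqref{eq:Hlim} and \eqref{eq:conc} we conclude that
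\[
\liminf_{\delta\to0}\Bigl(-\int H_0\,\Delta_{N,N+1}\,ds\Bigr)\gtrsim\frac{H(u-z)+H(u+z)}z .
\]
By \eqref{eq:Hlim} and \eqref{eq:dom}, the integral of the right side of \eqref{eq:three} tends to zero. Fatou's lemma, which applies thanks to \eqref{eq:dom}, now gives
\[
\av{\tfrac\rho z\bigl(H(u-z)+H(u+z)\bigr)}=0 .
\]

Let $S$ be the support of $\nu$ in $\{\rho>0\}$, and suppose that it is not empty. For each state in $S$ we have $H(u\pm z)=0$ by continuity, whereas $H>0$ on $(u-z,u+z)$ by Lemma~\ref{lem:kernel}. These intervals are therefore components of $\{H>0\}$, and different states have disjoint intervals. Hence $S$ is countable and contains an atom, of mass $\mu>0$, say. If $f$ and $g$ are supported in the open interval of this atom, \eqref{eq:tartar} reduces to $(\mu-\mu^2)\Delta(f,g)=0$ at the atom. Let $f\to1$ and $g\to s$ in $L^1$ of the interval. Then $\Delta(f,g)\to p>0$ by \eqref{eq:basic} and Lemma~\ref{lem:kernel}, and so $\mu=1$.
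\end{proof}

\section{The viscous approximation}\label{sec:visc}
For $0<\eps\le\eps_0\le1$ we consider the Navier--Stokes system
\begin{equation}\label{eq:NS}
\begin{cases}
\rho_t+(\rho u)_x=0,\\
(\rho u)_t+\bigl(\rho u^2+p(\rho,w)\bigr)_x=\eps u_{xx},\\
(\rho w)_t+(\rho uw)_x=0 .
\end{cases}
\end{equation}
Let $\alpha=(\gamma_--1)/(2\gamma_--1)\in(0,\frac12)$. We call a family of initial data $(\rho_0^\eps,u_0^\eps,w_0^\eps)$ \emph{admissible} if the following conditions hold uniformly in $\eps$.
\begin{enumerate}[label=\textbf{B}.\arabic*]
\item\label{B1} The data are smooth, and constant near $-\infty$ and near $+\infty$. Moreover $\rho_0^\eps>0$, $w_0^\eps\in K$, and $U_0^\eps\to U_0$ in $L^1_\loc$.
\item\label{B2} There are reference profiles $(\bar p^\eps,\bar u^\eps)$, with uniform bounds, which agree with the data near $\pm\infty$ and converge pointwise to $(\bar p,\bar u)$. The corresponding relative energy satisfies
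\[
\int\CE_0^\eps+\rho_0^\eps(r_0^\eps)^2\,\Phi(r_0^\eps)\,dx\lesssim1
\]
for some continuous, non-decreasing, unbounded function $\Phi\ge0$.
\item\label{B3} $\TV(w_0^\eps)\lesssim1$, $\ |\partial_xw_0^\eps|\lesssim\eps^{-\alpha}\rho_0^\eps$, and $\eps^2\int(\partial_x\rho_0^\eps)^2(\rho_0^\eps)^{-3}\,dx\lesssim1$.
\end{enumerate}

\begin{lemma}\label{lem:data}
If \ref{A1}--\ref{A4} hold, there is an admissible family with $\TV(w_0^\eps)\le\TV(w_0)$.
\end{lemma}

\begin{proof}
By \eqref{eq:coercive}, $\rho_0r_0^2$ is integrable on $\{r_0\ge R_0\}$. We can thus choose $\Phi$, vanishing on $[0,R_0]$, such that $\rho_0r_0^2\Phi(r_0)\in L^1$. Let $j$ be large. Outside $[-j,j]$, freeze $\bar p,\bar u,w_0$ at their values at $\pm j$, and take the reference state as data. Inside, replace $(\rho_0,u_0)$ by $(j^{-2},0)$ wherever $\rho_0<j^{-2}$ or $r_0>j$. On that set the old relative energy exceeds $c_0$, the new one is bounded, and the new $r$ is less than $R_0$. So the integral in \ref{B2} is bounded in $j$, and the conserved variables converge in $L^1_\loc$.

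The new data are bounded and bounded away from the vacuum. A sufficiently fine mollification therefore preserves these two properties, and it does not increase the variation of $w_0$. Finally, let $j=j(\eps)$ tend to infinity so slowly that \ref{B3} holds for small $\eps$.
\end{proof}

For the rest of this section we assume \ref{A1}--\ref{A4}, fix an admissible family, and omit the index $\eps$. The mass coordinate $y$ is defined by
\begin{equation}\label{eq:y}
y_x=\rho,\qquad y_t=-\rho u,\qquad y(0,0)=0 .
\end{equation}
In the coordinates $(y,t)$ the last equation of \eqref{eq:NS} says that $w=W(y)$, where $W(y(x,0))=w_0(x)$. With $v=1/\rho$, the other two become
\[
v_t=u_y,\qquad u_t+p(1/v,W(y))_y=\eps(u_y/v)_y .
\]
We use the classical local theory for this system, see \cite{Kanel}; the coefficient $W$ only adds a smooth, compactly supported term of lower order. There is a smooth solution on a maximal interval $[0,T_\eps)$, with $v>0$ and with $(v-v_0,u-u_0)$ continuous in time in every $H^j$. It can be continued as long as $v$, $1/v$ and $\|v_y\|_{L^2}$ stay bounded, since the equation for $u$ is then uniformly parabolic and $\|u_y\|_\infty^2\le2\|u_y\|_2\|u_{yy}\|_2$ closes its $H^1$ estimate.

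Let $T<T_\eps$. Double integrals are over $\R\times(0,T)$, and all constants remain bounded when $T$ does. Define the accumulated variation
\[
V(x,t)=\int_{-\infty}^{y(x,t)}\Bigl(|W'(s)|+\frac1{1+s^2}\Bigr)ds .
\]
The second term is included to gain integrability of the density. By \ref{B3},
\begin{equation}\label{eq:V}
V_t+uV_x=0,\qquad0\le V\lesssim1,\qquad V_x=|w_x|+\frac\rho{1+y^2}\lesssim\eps^{-\alpha}\rho .
\end{equation}

\begin{lemma}\label{lem:energy}
We have
\[
\sup_{t\le T}\int\CE\,dx+\eps\iint u_x^2\,dxdt+\eps\int_0^T\|u\|_\infty^2\,dt\lesssim1 .
\]
\end{lemma}

\begin{proof}
Let $D_t=\partial_t+u\partial_x$ and $\sigma=p-\eps u_x$. Then $\rho D_tu=-\sigma_x$, $\rho D_te=-pu_x$ and $D_t\bar h=u\bar p'/\bar\rho$. It follows that
\begin{multline}\label{eq:relen}
\CE_t+\bigl(u\CE+(u-\bar u)(\sigma-\bar p)\bigr)_x+\eps u_x^2\\
=-\bar u'\bigl(\sigma-\bar p+\rho u(u-\bar u)\bigr)+\bar p'\bigl(\bar u-\rho u/\bar\rho\bigr).
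\end{multline}
By \eqref{eq:coercive}, the right side is at most $\frac\eps2u_x^2+C(|\bar u'|+|\bar p'|)(1+\CE)$. Since $\bar u'$ and $\bar p'$ are bounded in $L^1\cap L^\infty$, Gronwall's inequality bounds the first two terms. Consequently, at each time, every interval of a certain fixed length contains a point where $\CE\le c_0$. By \eqref{eq:coercive}, $\|u\|_\infty\lesssim1+\|u_x\|_2$.
\end{proof}

The next estimate starts from an identity of Kanel' \cite{Kanel}, as in \cite{CP}. The variation of $w$ produces an error which we cannot yet control. Set
\[
\CD=\eps\Bigl(u_x^2+\frac{p_x^2}{a^2}+r^2V_x^2\Bigr),\qquad J=1+\iint pV_x\,dxdt<\infty .
\]

\begin{lemma}\label{lem:kanel}
We have
\[
\sup_{t\le T}\eps^2\int\frac{\rho_x^2}{\rho^3}\,dx+\iint\CD\,dxdt\lesssim J .
\]
\end{lemma}

\begin{proof}
The function $\xi=\eps\rho_x/\rho^2$ satisfies $\rho D_t(u+\xi)=-p_x$. Let $\CE^\sharp$ be $\CE$ with $u+\xi$ in place of $u$. The computation leading to \eqref{eq:relen} gives
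\begin{multline*}
\CE^\sharp_t+\bigl(u\CE^\sharp+(u-\bar u)(p-\bar p)\bigr)_x+\xi p_x\\
=-\bar u'\bigl(p-\bar p+\rho u(u+\xi-\bar u)\bigr)+\bar p'\bigl(\bar u-\rho u/\bar\rho\bigr).
\end{multline*}
The right side is at most $C(|\bar u'|+|\bar p'|)(1+\CE+\CE^\sharp)$. Since $|p_x-p_\rho\rho_x|\lesssim p|w_x|$, we get from \eqref{eq:sizes} and \eqref{eq:V} that
\[
\xi p_x\ge\frac{\eps p_x^2}{2a^2}-C\eps z^2V_x^2,\qquad\eps z^2V_x^2\lesssim pV_x .
\]
Also $\rho\xi^2\lesssim\CE+\CE^\sharp$. Gronwall's inequality and Lemma~\ref{lem:energy} now bound everything except $\eps\iint u^2V_x^2$. As $|z_x|\lesssim|p_x|/a+z|w_x|$ by \eqref{eq:aw}, they also give $\eps\iint z_x^2\lesssim J$.

Fix $t$, and suppose that $\rho_*=\|\rho\|_\infty$ is large. Let $z_*\gtrsim\rho_*^{\theta_-}$ be the value of $z$ at a point where $\rho=\rho_*$. On the maximal interval around this point where $z>z_*/2$, we have $\CE\gtrsim\rho_*z_*^2$, by \eqref{eq:sizes} and \eqref{eq:coercive}. Its length is therefore at most $C/(\rho_*z_*^2)$, and the Cauchy--Schwarz inequality gives $\rho_*z_*^4\lesssim\|z_x\|_2^2$. Since $1+4\theta_-=1/(1-2\alpha)$, in all cases
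\[
\|\rho\|_\infty\lesssim\bigl(1+\|z_x\|_2^2\bigr)^{1-2\alpha}.
\]
Using \eqref{eq:V} twice, we conclude that
\[
\eps\int u^2V_x^2\,dx\lesssim\eps^{1-\alpha}\|\rho\|_\infty\int\bigl(V_x+\eps^{-\alpha}\rho(u-\bar u)^2\bigr)dx\lesssim\eps^{1-2\alpha}\|\rho\|_\infty\lesssim1+\eps\|z_x\|_2^2 .
\]
Integration in time completes the proof.
\end{proof}

\subsection{An estimate along particle paths}
Let $(\eta,q)=(\eta[\psi],q[\psi])$. From $\rho D_tp=-a^2u_x$, $D_tw=0$ and \eqref{eq:pair} we get the entropy balance
\begin{equation}\label{eq:balance}
\begin{aligned}
(\rho\eta)_t+(\rho u\eta+q)_x&=\eps\eta_uu_{xx}+\nabla_wq\cdot w_x\\
&=\eps(\eta_uu_x)_x-\eps\eta[\psi'']u_x^2+\CR[\psi],
\end{aligned}
\end{equation}
where
\[
\CR[\psi]=\nabla_wq[\psi]\cdot w_x-\eps u_x\Bigl(\frac{q[\psi'']}{a^2}p_x+\nabla_w\eta[\psi']\cdot w_x\Bigr).
\]
By \eqref{eq:basic}, $\CR[s^2/2]=0$. Hence \eqref{eq:bounds} gives
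\begin{equation}\label{eq:R}
\begin{gathered}
|\CR[\psi]|\lesssim\min\bigl\{\rms{\psi''},\rms{\psi''-1}\bigr\}\,(\CD+pzV_x),\\
\eps\,|(\eta_u)_x|^2\lesssim\rms{\psi''}^2\,\CD .
\end{gathered}
\end{equation}
Fix a smooth even function $g$ with $0\le g\le1$, $g=0$ on $[-1,1]$ and $g=1$ outside $[-2,2]$. For $R\ge R_0$ set $g_R=g(\cdot/R)$ and
\[
\Theta(R)=\sup_{t\le T}\int_{r>R}\rho r^2\,dx+\eps\iint_{r>R}u_x^2\,dxdt .
\]
This function is non-increasing, and $\Theta\lesssim1$ by Lemma~\ref{lem:energy}.

\begin{lemma}\label{lem:side}
There is a constant $L\ge2$ such that, for all $R\ge R_0$ and $X>0$,
\[
\iint_{r>LR}\bigl(\one_{|x|<X}\,\rho r^3+prV_x\bigr)dxdt\le C_X\Bigl(\sqrt{\Theta(R)J}+\iint_{R<r\le LR}pzV_x\,dxdt\Bigr).
\]
\end{lemma}

\begin{proof}
Let $\psi$ be the odd function with $\psi'(s)=\int_0^{|s|}g_R$. Then $\eta$ and $q$ vanish for $r\le R$, $|\eta|\le r^2$, and $0\le\eta_u\le r$. On $I$ we have $\psi'(s)\ge|s|-2R\ge s^2/r-2R$. By \eqref{eq:basic},
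\[
\eta_u=\eta[\psi']\ge\frac{u^2+2e}r-2R\ge cr-2R
\]
for some $c>0$. We insert this in \eqref{eq:qint} for $z/2\le z'\le z$. We also integrate it in the velocity from $u/2$ to $u$, noting that $\eta(z,0)=0$. For $L$ large this shows that $q$ and $F=\rho u\eta+q$ satisfy
\begin{equation}\label{eq:flux}
F\ge q\ge0\ \text{ everywhere},\qquad q\gtrsim pr\ \text{ and }\ F\gtrsim\rho r^3\ \text{ for }r>LR .
\end{equation}
By \eqref{eq:bounds}, $|\nabla_wq|\lesssim pz\one_{r>R}$. Hence there is a constant $\Lambda$, independent of $R$, with
\begin{equation}\label{eq:absorb}
|\nabla_wq|\le\Lambda q+Cpz\one_{R<r\le LR}.
\end{equation}

Choose a smooth non-decreasing $\omega:\R\to[1,2]$, constant near $\pm\infty$, with $\omega'>0$ on $[-X,X]$. Multiply \eqref{eq:balance} by
\[
G=\omega(x)\,e^{(\Lambda+1)V}\approx1
\]
and integrate. There are no terms at infinity, since $r<R_0$ there. As $V$ is transported, we obtain
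\begin{multline*}
\iint e^{(\Lambda+1)V}\omega'F+G\bigl((\Lambda+1)qV_x+\nabla_wq\cdot w_x\bigr)\,dxdt\\
=\Bigl[\int G\rho\eta\,dx\Bigr]_{t=0}^{t=T}+\eps\iint u_x(G\eta_u)_x\,dxdt .
\end{multline*}
Since $|w_x|\le V_x$, \eqref{eq:absorb} shows that the bracket multiplying $G$ is at least $qV_x-CpzV_x\one_{R<r\le LR}$. The first term on the right is at most $C\Theta(R)$. In the second, the integrand vanishes for $r\le R$, and \eqref{eq:R} gives
\[
\eps|(G\eta_u)_x|^2\lesssim\CD+\eps r^2(\omega')^2 .
\]
The integral of this is at most $C_XJ$, by Lemmas~\ref{lem:energy} and \ref{lem:kanel} and the bound $z^2\lesssim1+\CE$. The Cauchy--Schwarz inequality and \eqref{eq:flux} finish the proof.
\end{proof}

We can now close the estimates.

\begin{lemma}\label{lem:closed}
The solution of \eqref{eq:NS} is global, and for every $T$,
\begin{equation}\label{eq:closed}
\iint\bigl(\CD+prV_x\bigr)\,dxdt\lesssim1 .
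\end{equation}
\end{lemma}

\begin{proof}
Take $R=R_0$ and $X=1$ in Lemma~\ref{lem:side}. Where $r\le LR_0$ the pressure is bounded, and $\iint V_x\lesssim1$. Therefore $J+\iint prV_x\lesssim\sqrt J$. Thus $J\lesssim1$, and \eqref{eq:closed} follows from Lemma~\ref{lem:kanel}.

As in the proof of Lemma~\ref{lem:energy}, every interval of a fixed length contains a point where $\rho\approx1$. On such an interval,
\[
\int|(\log\rho)_x|\,dx\le\Bigl(\int\rho\,dx\Bigr)^{1/2}\Bigl(\int\frac{\rho_x^2}{\rho^3}\,dx\Bigr)^{1/2}\lesssim\frac1\eps .
\]
So for fixed $\eps$ the quantities $v$, $1/v$ and $\int(v_y/v)^2dy=\int\rho_x^2\rho^{-3}dx$ are bounded on bounded time intervals. Hence $T_\eps=\infty$.
\end{proof}

To prove \eqref{eq:entropy} we must also exclude concentrations of the energy flux.

\begin{lemma}\label{lem:tails}
For all $X$ and $T$,
\[
\lim_{R\to\infty}\sup_\eps\Bigl(\Theta(R)+\iint_{|x|<X,\ r>R}\rho r^3\,dxdt\Bigr)=0 .
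\]
\end{lemma}

\begin{proof}
If $I$ meets $[-2R,2R]$ and $r\ge4R$, then $z\ge r/4$. Hence $\rms{1-g_R}^2\lesssim R/r$ for all states, and
\[
\tau_R:=\min\bigl\{\rms{g_R},\rms{1-g_R}\bigr\}\lesssim\one_{r>R}\sqrt{R/r},\qquad\sum_j\tau_{2^j}\lesssim1 .
\]
Let $\psi$ be the even function with $\psi''=g_R$ and $\psi(0)=0$. Then $0\le\eta[\psi]\le r^2\one_{r>R}$ and $\eta[g_R]\ge0$. We have $\psi\ge s^2/4-2R^2$ and $\eta[g_R]=1-\eta[1-g_R]$. So there is a constant $L'$ such that $\eta[\psi]\gtrsim r^2$ and $\eta[g_R]\ge\frac12$ for $r>L'R$. Integrating \eqref{eq:balance} over $\R\times(0,t)$ and using \eqref{eq:R} and \ref{B2}, we find
\[
\Theta(L'R)\lesssim\frac1{\Phi(R)}+\iint\tau_R\,(\CD+pzV_x)\,dxdt .
\]
Average this over $R=2^j$, $l<j\le2l$. By \eqref{eq:closed},
\[
\Theta(L'4^l)\lesssim\frac1{\Phi(2^l)}+\frac1l ,
\]
which proves the claim for $\Theta$. Next average the estimate of Lemma~\ref{lem:side} over $R=L^j$, $l<j\le2l$. The sets $\{R<r\le LR\}$ are disjoint, so \eqref{eq:closed} gives
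\[
\iint_{|x|<X,\ r>L^{2l+1}}\rho r^3\,dxdt\le C_X\Bigl(\sqrt{\Theta(L^l)}+\frac1l\Bigr).\qedhere
\]
\end{proof}

\section{Convergence to an entropy solution}\label{sec:conv}
We keep the assumptions of Section~\ref{sec:visc} and restore the index $\eps$. Subsequences are not relabeled. We first treat the transported variables.

\begin{lemma}\label{lem:w}
Along a subsequence, $\rho^\eps\rightharpoonup\rho$ in $L^{\gamma_-}_\loc$, $y^\eps\to y$ locally uniformly, and $W^\eps\to W$ pointwise. With $w=W\circ y$ we have
\[
\rho^\eps|w^\eps-w|\to0\quad\text{in }L^1_\loc(\R\times[0,\infty)).
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:energy}, $y^\eps_x$ is bounded in $L^\infty(0,T;L^{\gamma_-}_\loc)$ and $y^\eps_t$ in $L^\infty(0,T;L^1_\loc)$. So, locally, $y^\eps$ is uniformly H\"older continuous in $x$, and its averages over intervals of length $h$ are Lipschitz in $t$ with constant $C/h$. The family is thus equicontinuous, and $y^\eps(0,0)=0$. The first three assertions follow from weak compactness and the theorems of Arzel\`a--Ascoli and Helly. In the limit, $y_x=\rho$.

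Consider a compact subset of $\R\times[0,T]$, on which $|y^\eps|\le Y$. For a continuous function $\tilde W$,
\[
|w^\eps-w|\le|W^\eps-\tilde W|(y^\eps)+|\tilde W(y^\eps)-\tilde W(y)|+|\tilde W-W|(y).
\]
Multiply by $\rho^\eps$ and integrate. In the first term we change variables, the second tends to zero, and in the third we use $\rho^\eps\rightharpoonup\rho$ and then change variables. The upper limit is at most $2T\|W-\tilde W\|_{L^1(-Y,Y)}$, which can be made arbitrarily small.
\end{proof}

\begin{lemma}\label{lem:compact}
The functions $\rho^\eps(1+z^\eps)$ are bounded in $L^\ell_\loc$ for some $\ell>2$. For every $f\in C_c^\infty(\R)$, the sequence $\partial_tA_f^\eps+\partial_xQ_f^\eps$ is precompact in $H^{-1}_\loc(\R\times(0,\infty))$.
\end{lemma}

\begin{proof}
For $\rho\ge1$ we have $\rho z\lesssim z^{1+1/\theta_-}$. With $\ell=2+\theta_-/(1+\theta_-)$, it follows from \eqref{eq:V} that the viscous solutions satisfy
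\[
\bigl(\rho(1+z)\bigr)^\ell\lesssim1+\rho^2z^3\lesssim1+(1+y^2)\,prV_x .
\]
Since $y^\eps$ is locally bounded, \eqref{eq:closed} gives the first claim. By \eqref{eq:AQ}, the sequence in the second claim is bounded in $W^{-1,\ell}_\loc$. It is given by \eqref{eq:balance} with $\psi=f$. The term $\eps(\eta_uu_x)_x$ tends to zero in $H^{-1}_\loc$, because $\eta_u$ is bounded. The other terms are bounded in $L^1_\loc$ by \eqref{eq:R} and \eqref{eq:closed}. Lemma~\ref{lem:murat} applies.
\end{proof}

\begin{theorem}\label{thm:main}
Assume \ref{A1}--\ref{A4}. Then \eqref{eq:system} has an entropy solution on $\R\times[0,\infty)$, in the sense of Definition~\ref{def:entropy}.

More precisely, for every admissible family of data, \eqref{eq:NS} has global smooth solutions. Every sequence $\eps\to0$ has a subsequence along which
\[
(\rho^\eps,\rho^\eps u^\eps,\rho^\eps w^\eps,E^\eps)\to(\rho,\rho u,\rho w,E)\quad\text{in }L^1_\loc(\R\times[0,\infty)),
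\]
together with the corresponding fluxes, where $(\rho,u,w)$ is an entropy solution. This solution satisfies $\CE\in L^\infty(0,T;L^1(\R))$ for every $T$, $\rho r^3\in L^1_\loc$, and $\TV(w(\cdot,t))\le\sup_\eps\TV(w_0^\eps)$.
\end{theorem}

\begin{proof}
Admissible data and global viscous solutions exist by Lemmas~\ref{lem:data} and \ref{lem:closed}. Take the subsequence of Lemma~\ref{lem:w}, and let $\nu_{x,t}$ be a Young measure of $(\rho^\eps,\rho^\eps u^\eps,w^\eps)$. By Lemma~\ref{lem:w}, for almost every $(x,t)$ the last component equals $w(x,t)$ at $\nu_{x,t}$-almost every state of positive density. As $A_f$ and $Q_f$ vanish at the vacuum, we may freeze their last argument at $w(x,t)$.

Lemmas~\ref{lem:compact} and \ref{lem:div} show that $\av{\rho^2(1+z)^2}<\infty$ and that \eqref{eq:tartar} holds almost everywhere, first for a countable dense set of $f$ and $g$, and then, by \eqref{eq:AQ}, for all of them. We apply Theorem~\ref{thm:reduction}. On the set where the weak limit $\rho$ is positive, $\nu_{x,t}$ is a Dirac mass, which defines $u$. Along a further subsequence, $(\rho^\eps,u^\eps,w^\eps)\to(\rho,u,w)$ almost everywhere on this set, and $\rho^\eps\to0$ almost everywhere on its complement. There we put $u=0$.

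Let $\Psi(\rho,u,w)$ be continuous for $\rho>0$, with $|\Psi|\lesssim\rho(1+r^3)$. The truncation $(1-g_R(r))\Psi$ is bounded by $C_R\min\{\rho,1\}$. It therefore converges almost everywhere and in $L^1_\loc$. The remainder $g_R(r)\Psi$ is uniformly small in $L^1_\loc$ for large $R$, by Lemma~\ref{lem:tails} and Fatou's lemma. Thus
\[
\Psi(\rho^\eps,u^\eps,w^\eps)\to\Psi(\rho,u,w)\quad\text{in }L^1_\loc(\R\times[0,\infty)).
\]
This covers all densities and fluxes in \eqref{eq:weak} and \eqref{eq:entropy}. The same truncation, with \ref{B1} and \ref{B2}, gives $E_0^\eps\to E_0$ in $L^1_\loc(\R)$.

Since $\eps u_x^\eps\to0$ in $L^2_\loc$, we obtain \eqref{eq:weak}. For $\psi=s^2/2$, the balance \eqref{eq:balance} gives
\[
E^\eps_t+\bigl(u^\eps(E^\eps+p^\eps)\bigr)_x\le\eps(u^\eps u^\eps_x)_x .
\]
Splitting at $r^\eps=R$ and using Lemma~\ref{lem:energy}, we find
\[
\eps\int_0^T\!\!\int_{-X}^X|u^\eps u^\eps_x|\,dxdt\le C_X\bigl(R\sqrt\eps+\sqrt{\Theta(R)}\bigr).
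\]
We let $\eps\to0$ and then $R\to\infty$. By Lemma~\ref{lem:tails}, \eqref{eq:entropy} follows. The bound for $\CE$ comes from Lemma~\ref{lem:energy} and Fatou's lemma. Finally, $y(\cdot,t)$ is monotone, so $\TV(w(\cdot,t))\le\TV(W)\le\sup_\eps\TV(w_0^\eps)$.
\end{proof}

\begin{remark}
We make no claim of uniqueness. Also, \eqref{eq:system} conserves $\rho w$ and dissipates energy, so it differs across shocks from the full Euler system, which conserves energy. The pressures of \cite{AC} and \cite{HRS} violate \ref{A1} and \ref{A2} respectively, and are not covered.
\end{remark}

\section{Examples}\label{sec:ex}
It remains to check \ref{A1} and \ref{A2} for the models named in the introduction. Both hold for every finite sum
\begin{equation}\label{eq:sum}
p(\rho,w)=\sum_ic_i(w)\rho^{\gamma_i},\qquad1<\gamma_i<3,
\end{equation}
with smooth coefficients that are positive on $K$. Indeed, $\rho p_{\rho\rho}/p_\rho$ is a convex combination of the numbers $\gamma_i-1$, and $|\nabla c_i|\lesssim c_i$. In each example below, Theorem~\ref{thm:main} gives a global entropy solution for all data satisfying \ref{A3} and \ref{A4}.

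\subsection{Potential temperature and thermal shallow water}
The pressure $p=(\rho w)^\gamma$, with $1<\gamma<3$ and $K\subset(0,\infty)$, has the form \eqref{eq:sum}. So does $p=ce^{(\gamma-1)w}\rho^\gamma$, where $w$ is the specific entropy. The latter gives the system of \cite{FHK} without the diffusion term, and we need no restriction on the size of the data. With depth $\rho$, buoyancy $w>0$ and $p=\frac12w\rho^2$, we obtain the thermal shallow water (Ripa) equations over a flat bottom. Dry regions are allowed.

\subsection{Ideal magnetohydrodynamics}
An isentropic, perfectly conducting gas in a transverse magnetic field $B$ obeys
\[
\rho_t+(\rho u)_x=0,\qquad(\rho u)_t+\bigl(\rho u^2+\rho^\gamma+\tfrac12B^2\bigr)_x=0,\qquad B_t+(Bu)_x=0 .
\]
With $w=B/\rho$, the total pressure is $\rho^\gamma+\frac12w^2\rho^2$. The theorem applies for all $1<\gamma<3$ if $B_0=\rho_0w_0$, where $w_0$ has bounded variation and a positive lower bound. For $\gamma=2$ the pressure is $(1+\frac12w^2)\rho^2$, and $w_0$ may vanish or change sign. Here \eqref{eq:NS} is the viscous, non-resistive system.

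\subsection{Two fluids with a common velocity}
Let $\rho w$ and $\rho(1-w)$ be the partial densities of two fluids with exponents $\gamma_1,\gamma_2\in(1,3)$, and let $K\subset(0,1)$. The law $p=(\rho w)^{\gamma_1}+(\rho(1-w))^{\gamma_2}$ has the form \eqref{eq:sum}.

If instead the fluids are in pressure equilibrium, $p$ is defined implicitly by
\[
\frac1\rho=wp^{-\beta_1}+(1-w)p^{-\beta_2},\qquad\beta_i=\frac1{\gamma_i}\in(\tfrac13,1).
\]
Let $t_1=\rho wp^{-\beta_1}$ and $t_2=1-t_1$ be the volume fractions, and set $\mu_j=t_1\beta_1^j+t_2\beta_2^j$. Differentiation gives
\[
p_\rho=\frac p{\rho\mu_1},\qquad\frac{\rho p_{\rho\rho}}{p_\rho}=\frac{\mu_1+\mu_2}{\mu_1^2}-2 .
\]
The last quantity is positive, since $\mu_2\ge\mu_1^2$ and $\mu_1<1$. From $(3\beta_i-1)(1-\beta_i)>0$ we get $3\mu_2<4\mu_1-1$, and therefore
\[
3\bigl(4\mu_1^2-\mu_1-\mu_2\bigr)>(3\mu_1-1)(4\mu_1-1)>0 .
\]
So it is also less than $2$. These strict bounds hold for all $t_1$ in the compact interval $[0,1]$, which proves \ref{A1}. Finally, $p\,\partial_pt_1=(\beta_2-\beta_1)t_1t_2$, and the $w$-derivatives of $t_1$ and $\log\rho$ at fixed $p$ are bounded near $K$. This proves \ref{A2}.

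\end{document}
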